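# The multi-variable $p$-adic Birch and Swinnerton-Dyer conjecture over abelian and CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Disegni's multi-variable $p$-adic Birch and Swinnerton-Dyer conjecture, in analytic rank at most one, for the base change of any elliptic curve over $\mathbf Q$ to any abelian number field. We also prove it for the base change of a modular non-CM elliptic curve over a totally real field to a CM quadratic extension, under a parity condition which is automatic when the primes above $p$ split. The ordinary prime $p$ and the number of exceptional zeros are arbitrary.

## 1. Introduction

Disegni [D20] extended the $p$-adic Birch and Swinnerton-Dyer conjecture of Mazur–Tate–Teitelbaum [MTT] to number fields, where the $p$-adic $L$-function has several variables and may have several exceptional zeros. He proved it in analytic rank at most one for curves over $\mathbf Q$ and for their base changes to imaginary quadratic fields, under hypotheses on $p$, the conductor and the discriminant. In that range every non-zero coefficient of the leading term is either purely cyclotomic, or of degree at most one in the cyclotomic variable.

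We remove those hypotheses and pass to fields of arbitrary degree. The leading term then has mixed coefficients of neither kind, and the main task is to compute them.

### 1.1. The conjecture

Fix a prime $p$ and an isomorphism $\mathbf C\cong\overline{\mathbf Q}_p$. Let $A$ be an elliptic curve over a number field $K$ which is *ordinary at $p$*, that is, has good ordinary or multiplicative reduction at all $w\mid p$. Let $S$ be the set of *exceptional* primes, those $w\mid p$ of split multiplicative reduction, and let $q_w$ be the Tate period at $w\in S$.

Let $\Gamma_K$ be the Galois group of the compositum of the $\mathbf Z_p$-extensions of $K$. The $p$-adic $L$-function is the bounded measure on $\Gamma_K$ whose values at finite order characters are
$$L_p(A,\chi)=\prod_{w\mid p}e_w(\chi)\cdot L(A,\chi,1),$$
with the usual factors $e_w$ recalled in §2.1.

A *logarithm* of $K$ is a continuous homomorphism $\ell\colon\Gamma_K\to\mathbf Q_p$. We view it as a function on idèles, with components $\ell_w$, and put
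$$\lambda_w(\ell)=\ell_w(q_w)/\mathrm{ord}_w(q_w)\qquad(w\in S).$$
Let $h_\ell$ be the canonical $p$-adic height and $h_{\rm NT}$ the Néron–Tate height, both normalised over $K$.

Suppose that $r=r(A):=\mathrm{ord}_{s=1}L(A,s)\le1$. If $r=1$, let $P\in A(K)\otimes\mathbf Q$ be non-zero, let $u_w\in\mathcal O_w^\times\otimes\mathbf Q$ be its lift under the Tate uniformisation, and put $C=L'(A,1)/h_{\rm NT}(P,P)$. Define
$$\Psi(\ell)=\begin{cases}L(A,1)\displaystyle\prod_{w\in S}\lambda_w(\ell)&(r=0),\\[2mm] C\Big(h_\ell(P,P)\displaystyle\prod_{w\in S}\lambda_w(\ell)-\sum_{w\in S}\frac{\ell_w(u_w)^2}{\mathrm{ord}_w(q_w)}\prod_{w'\ne w}\lambda_{w'}(\ell)\Big)&(r=1).\end{cases}$$

**Conjecture $(\mathrm{BSD}_p)$, for $r\le 1$.** *The group $A(K)$ has rank $r$, the group $\text{Ш}(A)[p^\infty]$ is finite, and for every logarithm $\ell$,*
$$L_p(A,e^{x\ell})=\prod_{w\mid p,\ w\notin S}e_w(\mathbf 1)\cdot\Psi(\ell)\,x^{r+|S|}+O(x^{r+|S|+1}).\tag{1.1.1}$$

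This is the conjecture of [D20, §1.1], with the extended regulator expanded and both sides multiplied by the period. The existence of $L_p(A)$ and rationality with respect to the Néron period are hypotheses of that conjecture. We do not need the rationality. The measure is constructed in §3.1 in all our cases, except when $K$ contains a field of complex multiplication of $A$. In that case $r=0$, $S=\emptyset$, and (1.1.1) is the interpolation property.

### 1.2. Results

**Theorem A.** *Let $E/\mathbf Q$ be an elliptic curve, $K$ an abelian number field, and $p$ a prime at which $A=E_K$ is ordinary. If $r(A)\le1$, then $(\mathrm{BSD}_p)$ holds.*

For $K=\mathbf Q$ or imaginary quadratic, this removes the conditions $(*)$, $(*')$ and the condition on the discriminant from [D20, Theorems A and B].

**Theorem B.** *Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$. Let $K$ be $F$ or a CM quadratic extension of $F$. Suppose that $A=E_K$ is ordinary at $p$, that $r(A)\le1$, and that*

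**(H)** *if $r(A)=1$, then $[F:\mathbf Q]$ is odd or the automorphic representation of $E$ is in the discrete series at some finite place not above $p$.*

*Then $(\mathrm{BSD}_p)$ holds. When $K\neq F$, condition (H) is automatic if the number of exceptional primes which are not split over $F$ is even, for instance if all primes above $p$ split in $K/F$.*

**A formula for mixed derivatives.** When $K$ is CM we write a logarithm as $\ell=s+t$, with $s$ invariant and $t$ anti-invariant under conjugation. The following formula does not require (H).

**Theorem C.** *Let $E/F$ be modular, let $K/F$ be a CM quadratic extension, and suppose that $A=E_K$ is ordinary at $p$ with $r(A)=1$. Then $L_p(A)$ vanishes to order at least $|S|+1$. Let $\Phi(\ell)$ be the coefficient of $x^{|S|+1}$ in $L_p(A,e^{x\ell})/\prod_{w\mid p,\,w\notin S}e_w(\mathbf 1)$. If no prime of $S$ is split over $F$, then*
$$\Phi(s+t)=\Phi(s)-C\sum_{w\in S}\frac{t_w(u_w)^2}{\mathrm{ord}_w(q_w)}\prod_{w'\ne w}\lambda_{w'}(s).$$

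**Outline of proofs.** The local components of a logarithm are not independent of each other. In §3 we make them independent, by allowing logarithms modulo $p^n$ to ramify at auxiliary primes and passing to a limit. In the enlarged space of variables, vanishing statements at one prime at a time force the leading term in rank one to have the form
$$\mathfrak a\prod_w\lambda_w-\sum_w\mathfrak b_w\prod_{w'\neq w}\lambda_{w'},$$
where $\mathfrak a$ is linear and $\mathfrak b_w$ is a quadratic form in $\ell_w$.

These invariants can be studied separately, and moved between fields by Artin formalism. In §4 we determine enough of them, from the $p$-adic Gross–Zagier formula at split primes and from $p$-adic uniformisation at non-split primes. The theorems are deduced in §5.

### 1.3. Miscellaneous remarks

**Earlier work.** In rank zero, the exceptional zero formula is due to Greenberg–Stevens [GS] over $\mathbf Q$, and to Mok [Mo], Spiess [Sp] and Barrera–Dimitrov–Jorza [BDJ] over totally real fields. For base changes see [BW1, Ge]. In rank one without exceptional zeros, the formula follows from the $p$-adic Gross–Zagier formulas of Perrin-Riou and Disegni [D17, D22]. With exceptional zeros, the closest results are those of Venerucci [Ve] and [D20]. Anticyclotomic derivatives are computed in [BD, BG, LP, Ca, MB].

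**Sources of the method.** Tame variables go back to Mazur–Tate [MT2]. Related limit constructions appear in Kriz–Nordentoft [KN] and, with ultrafilters, in Sweeting [Sw]. Proposition 3.3.1 combines the Greenberg–Stevens argument with the automorphic $\mathcal L$-invariants of [Sp, Ge], and lifts a class along a base-change family as in [BW2, GR]. The use of universal norms in §4.1 is suggested by [D20, §4.2]. The argument of §4.2 is a version of that of Bertolini–Darmon [BD].

**What is not proved.** We have not removed (H) from Theorem B. When it fails, the generic anticyclotomic root number is $+1$ over every CM quadratic extension of $F$, so the $p$-adic Gross–Zagier formula does not apply. The same condition occurs without exceptional zeros in [D22, §1.1]. We make no claim that $\Psi\ne0$.

## 2. Foundations

### 2.1. Local factors and test vectors

In §§2–4 curves need only be *potentially* ordinary at $p$. A *datum* consists of a curve $A=E_M$ and a finite order Hecke character $\xi$ of $M$. Here $E$ is modular over a totally real field $F$, and either $M=F$, or $M/F$ is a CM quadratic extension and $\xi=1$. We assume that the representation $\Pi$ of $G(\mathbf A_M)$ attached to $A$ is cuspidal, where $G=\mathrm{PGL}_2$.

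Each proof involves finitely many data. We fix:

- a finite Galois extension $M_0/\mathbf Q$ containing their fields and those cut out by their characters;
- a finite set $\Sigma\supsetneq\{p\}$ of rational primes, containing those ramified in $M_0$ and those below the bad primes of the curves;
- a sufficiently large finite extension $L/\mathbf Q_p$, with integers $\mathcal O$.

Between functions of a character $\chi$, the sign $\doteq$ means equality up to a factor $\chi(y)$ with $y$ independent of $\chi$. We write $d(a)=\mathrm{diag}(a,1)$, and $\varpi$ for a uniformiser. Additive characters $\psi$ have level zero.

For $w\mid p$, the representation $\Pi_w$ contains a vector $\varphi_w$ with Kirillov function $\alpha_w(y)|y|1_{\mathcal O_w}(y)$, where $\alpha_w$ is a smooth character with unit values. Let $S=\{w\mid p:\alpha_w\xi_w=1\}$. At such primes $\alpha_w^2=1$ and the reduction is potentially multiplicative, so $q_w$ and $\lambda_w$ are defined. In particular $E$ has no complex multiplication if $S\ne\emptyset$. Put
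$$\tau(\mu)=\int\mu(y)\psi(y)\,dy=\gamma(0,\mu^{-1},\psi),\qquad e_w(\chi)=\frac{\tau(\alpha_w\xi_w\chi_w)}{L_w(A,\xi\chi,1)},$$
the integral being over a large ball of $M_w$. These are the usual factors, as in [MTT]. (The arXiv version of [D20] prints $1-\alpha\chi(\mathfrak p)$ for $1-\alpha^{-1}\chi(\mathfrak p)^{-1}$.) We have $e_w(\mathbf 1)\neq0$ for $w\notin S$, and $e_w(\chi)=1-\chi(\varpi)^{-1}$ for $w\in S$ and $\chi_w$ unramified.

Let $R$ be a ring and $\alpha\colon M_w^\times\to R^\times$ a smooth character. For $m$ large, let $\mathcal C(\alpha)$ be the compact induction to $G(M_w)$ of the character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\alpha(a/d)$ of $\Gamma_0(\varpi^m)$. It has a generator $\varphi$ and an endomorphism $U$ given by
$$U\varphi=\alpha(\varpi)^{-1}\sum_{a\bmod\varpi}\begin{pmatrix}\varpi&a\\0&1\end{pmatrix}\varphi.$$
For a smooth character $\chi$ and large $j$, put
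$$f_\chi=\alpha(\varpi)^{-j}\sum_{a\in(\mathcal O_w/\varpi^j)^\times}(\alpha\chi)(a)\begin{pmatrix}\varpi^j&a\\0&1\end{pmatrix}\varphi.\tag{2.1.1}$$
The group $d(\mathcal O_w^\times)$ acts on $f_\chi$ by $\chi^{-1}$, and $U$ raises $j$ by one. When $\varphi$ is sent to $\varphi_w$, the zeta integral $Z(f,\chi)=\int\chi(y)f(y)\,d^\times y$ of the Kirillov model gives $Z(f_\chi,\chi)=\tau(\alpha_w\chi)$.

At a prime $\mathfrak q\nmid\Sigma$ with spherical vector $\varphi_{\mathfrak q}$, and for $\chi$ tamely ramified, put
$$f_\chi=\sum_{a\in(\mathcal O_{\mathfrak q}/\mathfrak q)^\times}\chi(a)\begin{pmatrix}1&a/\varpi\\0&1\end{pmatrix}\varphi_{\mathfrak q},\qquad e_{\mathfrak q}(\chi)=\frac{Z(f_\chi,\chi)}{L_{\mathfrak q}(A,\chi,1)}.\tag{2.1.2}$$
For unramified $\chi$, the Hecke relation gives $e_{\mathfrak q}(\chi)=\chi(\varpi)\big(a_{\mathfrak q}-\chi(\varpi)-\chi(\varpi)^{-1}\big)$.

Let $\mathrm{St}=C(\mathbf P^1(M_w),\mathcal O)/\mathcal O$. The map $\mathcal C(1)\to \mathrm{St}\otimes R$ with $\varphi\mapsto1_{\mathcal O_w}$ sends $f_\chi$ to $\chi1_{\mathcal O_w^\times}$.

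For a continuous homomorphism $\ell\colon M_w^\times\to\mathcal O$, let $\mathcal E(\ell)$ be the extension of $\mathcal O$ by $\mathrm{St}$ of Breuil and Spiess. It consists of pairs $(\phi,\rho)$, where $\rho\in\mathcal O$ and $\phi\colon M_w^2\smallsetminus0\to\mathcal O$ is a continuous function, taken modulo constants, with $\phi(cx,cy)=\phi(x,y)+\rho\ell(c)$.

A *$\chi$-form* on an $R[G(M_w)]$-module is a linear form $Z$ on the $\chi^{-1}$-eigenspace of $d(\mathcal O_w^\times)$ such that $Z(d(a)f)=\chi(a)^{-1}Z(f)$ for all $a\in M_w^\times$.

**Lemma 2.1.1.** *Let $R$ be an $\mathcal O$-algebra of finite cardinality.*

1. *If $\chi=\alpha^{\pm1}$, then every $U$-invariant $\chi$-form on $\mathcal C(\alpha)$ kills $f_\chi$.*
2. *If $\chi=1+\varepsilon\ell$ with $\varepsilon\in R$ and $\varepsilon^2=0$, then every $\chi$-form on $\mathcal E(\ell)\otimes R$ kills $f_\chi$.*

*Proof.* (1) If $\chi=\alpha^{-1}$, then $f_\chi=U^j\varphi-\chi(\varpi)d(\varpi)U^{j-1}\varphi$, and the claim follows. The identity
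$$\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}\varpi^j&a\\0&1\end{pmatrix}=\begin{pmatrix}\varpi^j&a^{-1}\\0&1\end{pmatrix}\begin{pmatrix}-a^{-1}&0\\\varpi^j&a\end{pmatrix}$$
shows that the Weyl element sends $f_{\chi^{-1}}$ to $\alpha(-1)f_\chi$. It also turns $\chi$-forms into $\chi^{-1}$-forms, which gives the case $\chi=\alpha$.

(2) Let $\phi(x,y)=1-\varepsilon\ell(y)$ for $|x|\le|y|$, and $\phi(x,y)=-\varepsilon\ell(x)$ otherwise. Then $(\phi,-\varepsilon)\in\mathcal E(\ell)\otimes R$. Modulo constants, $d(a)\phi=\phi(a^{-1}x,y)$ equals $\chi(a)^{-1}\phi$ for units $a$, and $\phi-\chi(\varpi)d(\varpi)\phi=f_\chi$. ∎

### 2.2. Height pairings

For a finite extension $H/K$, let $A^\dagger(H)$ be the group of points of $A(H)$ equipped with a lift $x_{\mathfrak w}\in H_{\mathfrak w}^\times$ at each prime $\mathfrak w$ above $S$. It contains the periods $q_{\mathfrak w}$, as lifts of $0$.

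A logarithm $\ell$ of $K$ defines, through $\ell\circ N_{H/K}$, the extended height pairing $\tilde h^H_\ell$ on $A^\dagger(H)$ ([MTT, II.6], [N93, §7.14], [D20, §2.1]). It is symmetric and satisfies the projection formula. It agrees with the canonical height on unit lifts, and $\tilde h_\ell(x,q_w)=\ell_w(x_w)$ over $K$.

*If every prime above $\Sigma$ outside $S$ splits completely in $H$, then the denominators of $\tilde h_\ell^H$ are bounded independently of $H$.* Indeed, we may suppose that $\ell$ is $\mathbf Z_p$-valued. The pairing is a sum of local splittings of the Poincaré biextension [MT1]. These are integral at good primes not above $p$. They are integral above $S$, where they come from the Tate theta function. The remaining ones belong to a fixed finite set of continuous splittings, each of which is bounded.

### 2.3. Gross–Zagier and Waldspurger formulas

Let $K/F$ be a CM quadratic extension with $r(E_K)=1$, and let $T$ be the torus $K^\times/F^\times$. There is a unique incoherent totally definite quaternion algebra $\mathbf B\supset\mathbf A_K$ for which
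$$\pi=\varinjlim_U\mathrm{Hom}(J_U,E)\otimes\mathbf Q$$
has a non-zero $T(\mathbf A)$-invariant functional. Here $J_U$ is the Jacobian of the Shimura curve $\mathrm{Sh}_U$. The pairing on $\pi$ is $(f_1,f_2)=f_1\circ f_2^\vee/\mathrm{vol}(\mathrm{Sh}_U)$, the volume being the degree of the Hodge bundle.

Fix a CM point $z$. For a character $\chi$ of $T(F)\backslash T(\mathbf A^\infty)$, let $P(f,\chi)$ be the average over this group of $\chi(a)f(za)$. For an automorphic form $f$ on a totally definite quaternion algebra $B\supset K$, let $p(f,\chi)$ be the average of $\chi(a)f(a)$. On such forms we use the Petersson pairing of total volume $2$.

In both cases let $\beta=\prod_v\beta_v$, where
$$\beta_v(f_1,f_2;\chi)=\frac{L(1,\eta_{K/F,v})\,L(1,\pi_v,\mathrm{ad})}{\zeta_{F,v}(2)\,L_v(A,\chi,1)}\int_{T(F_v)}\chi(a)\,(af_{1,v},f_{2,v})_v\,da.$$

**Theorem 2.3.1.** *There is a constant $c\neq0$, depending only on $E$, $K$ and the measures, with the following properties.*

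1. $h_{\rm NT}(P(f_1,\mathbf 1),P(f_2,\mathbf 1))=4c\,L'(A,1)\,\beta(f_1,f_2;\mathbf 1)$.
2. *Suppose that all $v\mid p$ split in $K$, that $\chi$ determines the same algebra $\mathbf B$, and that $e_p(\chi):=\prod_{w\mid p}e_w(\chi)\ne0$. For an invariant logarithm $s$,*
$$h_s(P(f_1,\chi),P(f_2,\chi^{-1}))=4c\,e_p(\chi)^{-1}\,\partial_sL_p(A,\chi)\,\beta(f_1,f_2;\chi),$$
*where $L_p$ is extended to the tame level of $\chi$ by the same interpolation formula.*
3. *For $f_1,f_2$ in the Jacquet–Langlands transfer to $B^\times$,*
$$p(f_1,\chi)\,p(f_2,\chi^{-1})=c\,L(A,\chi,1)\,\beta(f_1,f_2;\chi).$$

Parts 1 and 3 are [YZZ, Theorems 1.2 and 1.4]; see also [D17, §§1.1, 1.4]. The ratio of the constants there is $2$, because heights are normalised over $F$. Part 2 is [D17, Theorem B], with the constant corrected in [D23, §2.2 and Appendix B] and the assumption of potential crystallinity removed in [D22, Theorem B].

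By part 1 and [N07], $A(K)$ has rank one and $\text{Ш}(A)[p^\infty]$ is finite.

If $v=w\bar w$ splits, we identify $T(F_v)$ with the diagonal torus using $w$. The Plancherel formula in the Kirillov model then gives, with $c_v$ independent of $\chi$,
$$\beta_v(f_1,f_2;\chi)\doteq c_v\,\frac{Z(f_1,\chi_w)\,Z(f_2,\chi_w^{-1})}{L_v(A,\chi,1)}.\tag{2.3.1}$$

## 3. The shape of the leading term

In this section we fix a datum $(A,M,\xi)$.

### 3.1. Modular symbols

An *auxiliary set* is a finite set $Q$ of primes of $M$ with $a_{\mathfrak q}\ne2$, lying over rational primes outside $\Sigma$ which split completely in $M_0$. Put $\delta_Q=\prod_{\mathfrak q\in Q}(a_{\mathfrak q}-2)$. Let $\mathcal G_Q$ be the Galois group of the maximal abelian pro-$p$ extension of $M$ which is unramified outside $pQ$ and split at infinity.

For $u\mid\Sigma$ with $u\nmid p$, put $e_u(\chi)=L_u(A,\xi\chi,1)^{-1}$. For a finite order character $\chi$ of $\mathcal G_Q$, define
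$$\theta_Q(\chi)=L(A,\xi\chi,1)\prod_{w\in S}e_w(\chi)\prod_{u\mid\Sigma Q,\ u\notin S}\frac{e_u(\chi)}{e_u(\mathbf 1)}.$$
For $J\subset S$, define $\theta_Q^J$ by restricting to characters unramified at $S\smallsetminus J$ and omitting the factors at those primes.

**Proposition 3.1.1.** *The functions $\delta_Q\theta_Q^J$ are measures, with denominators bounded independently of $Q$.*

*Proof.* Let $\Delta=\mathrm{Div}^0\mathbf P^1(M)$, and let $b+1$ be the number of infinite places of $M$. For an $R[G(\mathbf A^\infty)]$-module $\mathcal C$, put
$$\mathcal H^i(\mathcal C)=H^i\big(G(M),\mathrm{Hom}_R(\Delta\otimes\mathcal C,R)\otimes(\xi_\infty\circ\det)\big).$$
When $\mathcal C$ is compactly induced from a neat level, this is the compactly supported cohomology of a locally symmetric space in degree $i+1$.

Let $\mathcal I$ be the set of fractional ideals. The group $H_b(M_+^\times,\mathbf Z[\mathcal I])$ is a sum of copies of $H_b(\mathcal O_{M,+}^\times,\mathbf Z)$ indexed by the narrow ideal classes. Let $\vartheta$ be the diagonal image of a class of infinite order.

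Let $\chi$ be an $R$-valued idèle class character, and let $f\in\mathcal C$ be a $\chi^{-1}$-eigenvector for $d(\widehat{\mathcal O}_M^\times)$. The map
$$\mathcal I\to\Delta\otimes\mathcal C,\qquad y\mapsto((\infty)-(0))\otimes\chi(y)d(y)f$$
is $M_+^\times$-equivariant. Pairing the image of $\vartheta$ with $\kappa\in\mathcal H^b(\mathcal C)$ defines $Z_\kappa(f,\chi)\in R$. This is functorial in $\mathcal C$ and $R$. Since $\vartheta$ is translation invariant, it is a $\chi_w$-form in each local component of $f$.

Take $\mathcal C=\mathcal C^p\otimes\bigotimes_{w\mid p}\mathcal C(\alpha_w)$, where $\mathcal C^p$ is the compact induction of $\mathcal O$ from a small tame level which is maximal outside $\Sigma$. Let $\kappa\in\mathcal H^b(\mathcal C)$ be any non-torsion class which is fixed by the $U_w$ and has the Hecke eigenvalues of $\Pi$ outside $\Sigma$. It defines a non-zero map $\mathcal C\to\Pi^\infty$. By the standard theory of modular symbols ([Sp], [De]), $Z_\kappa(f,\xi\chi)$ is a fixed non-zero multiple of the global zeta integral of the image of $f$.

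Choose the components of $f$ as follows:

- the vectors (2.1.1) and (2.1.2) for $\xi\chi$ at $p$ and at $Q$, except for the generator $\varphi$ at $S\smallsetminus J$;
- at the other primes above $\Sigma$, a fixed eigenvector whose image has Kirillov function a non-zero multiple of $\prod_u\xi_u^{-1}1_{\mathcal O_u^\times}$ (it exists because $\Pi$ is irreducible);
- the spherical generator elsewhere.

Then $Z_\kappa(f,\xi\chi)$ is a fixed non-zero multiple of $\delta_Q\theta_Q^J(\chi)$. The same vector is defined over the group ring over $\mathcal O$ of any relevant finite quotient of $\mathcal G_Q$, with $\chi$ the tautological character. This proves the bound. ∎

For $\xi=1$, using newvectors away from $p$ gives $L_p(A)$. Near $\mathbf 1$, it is $\prod_{w\mid p,\,w\notin S}e_w(\mathbf 1)\cdot\theta_\emptyset$ times a function with value $1$ at $\mathbf 1$.

### 3.2. Auxiliary variables

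A *limit logarithm* is a sequence $\ell=(\ell_n)$ of continuous homomorphisms $\ell_n\colon\mathcal G_{Q_n}\to\mathbf Z/p^n$ such that:

- the $Q_n$ are auxiliary sets with $\mathrm{ord}_p\,\delta_{Q_n}$ bounded;
- for each $u\mid\Sigma$, there is a continuous homomorphism $\ell_u\colon M_u^\times\to\mathbf Z_p$ which reduces to $\ell_{n,u}$ for every $n$.

Limit logarithms form a $\mathbf Z_p$-module containing the $\mathbf Z_p$-valued logarithms. They can be composed with norms and with conjugation.

**Lemma 3.2.1.** *Suppose that $E$ has no complex multiplication. Given continuous homomorphisms $\ell_w\colon M_w^\times\to\mathbf Z_p$ for $w\mid p$, there are an integer $k$ and a limit logarithm with components $p^k\ell_w$ at $w\mid p$ and $0$ at the other primes above $\Sigma$. One can take $Q_n=\{\mathfrak q_n\}$, with $\mathfrak q_n$ outside any given finite set and $\ell_n$ surjective on $\mathcal O_{\mathfrak q_n}^\times$.*

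*Proof.* Choose $\Sigma'\supset\Sigma$ such that the ring of $\Sigma'$-integers of $M$ is principal, and let $\mathcal U$ be its unit group. Let $\mathcal G$ be the absolute Galois group of $M_0(\mu_{p^\infty})$, and fix $\mathbf Z_p(1)\cong\mathbf Z_p$.

The Kummer map $\mathcal G\to\mathrm{Hom}(\mathcal U,\mathbf Z_p)$ has open image, so some $\sigma$ maps to $p^k\sum_w\ell_w$ for some $k$. The commutator subgroup of $\mathcal G$ maps to zero, and by Serre's theorem it has open image in $\mathrm{SL}(T_pE)$. We may therefore choose $\sigma$ with $\mathrm{tr}\,\sigma\neq2$.

By Chebotarev, choose a prime $\mathfrak q_n\nmid\Sigma'$ of degree one whose Frobenius is so close to $\sigma$ that:

- $\mathfrak q_n$ splits completely in $M_0(\mu_{p^n})$;
- $a_{\mathfrak q_n}-2$ has the same valuation as $\mathrm{tr}\,\sigma-2$;
- the power residue symbol $\mathcal O_{\mathfrak q_n}^\times\twoheadrightarrow\mathbf Z/p^n$ agrees on $\mathcal U$ with $p^k\sum_w\ell_w$.

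The idèle class group is $\big(\prod_{u\mid\Sigma'\infty}M_u^\times\times\prod_{u\nmid\Sigma'\infty}\mathcal O_u^\times\big)/\mathcal U$. Hence $p^k\sum_w\ell_w$ minus the residue symbol defines $\ell_n$. ∎

Fix a non-principal ultrafilter on the positive integers; all limits in $n$ are taken along it. Let $\ell^1,\dots,\ell^g$ be limit logarithms with common sets $Q_n$. The images of $\theta_{Q_n}$ in $L[(\mathbf Z/p^n)^g]$ have bounded denominators, so by compactness they have a limit
$$\Theta\in\mathcal O[[\mathbf Z_p^g]]\otimes L.$$
We expand $\Theta$ as a formal power series on $V=L^g$, by $[\gamma]\mapsto e^{\langle x,\gamma\rangle}$. We regard $x\in V$ as the combination $\ell=\sum x_i\ell^i$, which has local components $\ell_u$ for $u\mid\Sigma$. We define $\Theta^J$ likewise, for tuples unramified at $S\smallsetminus J$.

A relation $\doteq$ between uniformly bounded elements becomes, in the limit, an equality up to a power series with constant term $1$. By the formula for $e_{\mathfrak q}$, enlarging the $Q_n$ also multiplies $\Theta$ by such a series. Leading terms are therefore compatible with enlarging the tuple.

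Call a tuple *large* if the map $V\to\bigoplus_{w\in S}\mathrm{Hom}(M_w^\times,L)$ is surjective. Here and below homomorphisms are continuous. By Lemma 3.2.1, every tuple is contained in a large one.

### 3.3. Vanishing at one prime

**Proposition 3.3.1.** *Take a large tuple and $w\in S$, and let $V'=\{\ell\in V:\ell_w=0\}$. Then $\Theta$ vanishes on $V'$. So does $\partial_k\Theta$, for every $k\in V$ with $k_w(q_w)=0$.*

*Proof.* Choose a complement of $V'$ and identify it with $\mathrm{Hom}(M_w^\times,L)$. It suffices to treat $k$ in this complement. Let $v$ be the prime of $F$ below $w$.

*Step 1: families.* Hida's nearly ordinary Hecke algebra over $F$ is étale over weight space at the point given by $E$, and carries a nearly ordinary Galois representation [H89]. Fix positive integers $(k_\sigma)_{\sigma\colon F\to L}$, and restrict to a small disc in the corresponding line of self-dual weights. We obtain Hecke eigenvalues in $\Lambda=\mathcal O[[X]]$ and characters $\boldsymbol\alpha_{v'}\colon F_{v'}^\times\to\Lambda^\times$, for $v'\mid p$, with these properties:

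- At $X=0$ they are those of $E$. At infinitely many points $X=\zeta$ they are those of a nearly ordinary cohomological cuspidal representation $\pi_\zeta$ of $G(\mathbf A_F)$, of fixed tame level.
- The Galois representation restricts at $v$ to an extension of $\boldsymbol\alpha_v$ by $\boldsymbol\alpha_v^{-1}(1)$.
- The homomorphism $k_v=\frac d{dX}\log(\boldsymbol\alpha_v/\alpha_v)|_{X=0}$ restricts on $\mathcal O_v^\times$ to a non-zero multiple of $\sum_{\sigma\mid v}k_\sigma\log\circ\,\sigma$.

By the second property, the Kummer class of $q_v$ lifts to $H^1(F_v,\boldsymbol\alpha_v^{-2}(1)\bmod X^2)$. The obstruction to such a lifting is its cup product with $2k_v$, so $k_v(q_v)=0$, as in [GS]. By the third property, as $(k_\sigma)$ varies the $k_v$ span all homomorphisms killing $q_v$.

*Step 2: lifting the class.* Base change the family to $M$. All but finitely many $\pi_\zeta$ stay cuspidal, since $E$ has no complex multiplication. Let $\mathcal H^i_\Lambda$ be the inverse limit, over the finite quotients of $\Lambda$, of the ordinary parts of $\mathcal H^i(\mathcal C^p\otimes\bigotimes_{w'\mid p}\mathcal C(\boldsymbol\alpha_{w'}))$. Define $\mathcal H^i_\zeta$ likewise for $\Lambda/(X-\zeta)$.

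We use Hida's independence of level and weight ([H94], [KT, §6]; the proofs are the same with compact supports). The $\mathcal H^i_\Lambda$ are finite over $\Lambda$, and there are exact sequences
$$\mathcal H^{i-1}_\zeta\to\mathcal H^i_\Lambda\xrightarrow{X-\zeta}\mathcal H^i_\Lambda\to\mathcal H^i_\zeta\to\mathcal H_\Lambda^{i+1}.$$
For classical $\zeta$, the space $\mathcal H_\zeta^i[1/p]$ is ordinary compactly supported cohomology in degree $i+1$ and in the weight of the base change of $\pi_\zeta$.

Let $\mathsf N=\mathcal H^b_\Lambda[1/p]$. Let $\mathfrak P$ be the prime of the Hecke algebra over $\Lambda[1/p]$ defined by the family; it contains the $U_{w'}-1$. Put $\mathfrak m=(\mathfrak P,X)$.

For almost all $\zeta$ we have $\mathsf N/(X-\zeta)=\mathcal H^b_\zeta[1/p]$, in which the base change of $\pi_\zeta$ occurs. Hence $\mathfrak P$ lies in the support of $\mathsf N$. It is minimal there, so it is an associated prime of $\mathsf N_{\mathfrak m}$.

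The eigenvalues of $\Pi$ do not occur in $\mathcal H_0^{b-1}[1/p]$, since $b+1$ is the lowest cuspidal degree. So $\mathsf N_{\mathfrak m}$ has no $X$-torsion. Dividing by a power of $X$, we find an element of $\mathsf N_{\mathfrak m}$ killed by $\mathfrak P$ and not divisible by $X$. Clearing denominators gives a class $\boldsymbol\kappa\in\mathcal H^b_\Lambda$, fixed by the $U_{w'}$, whose specialisation at $0$ is a class $\kappa$ as in §3.1.

*Step 3: invariant directions.* Apply the construction of §3.1 to $\boldsymbol\kappa$ and pass to the limit in $n$. We get $\boldsymbol\Theta\in\Lambda[[\mathbf Z_p^g]]$, whose value at $X=0$ is a non-zero multiple of $\Theta$.

Let $\chi_w$ be the universal local character, and let $\rho=\boldsymbol\alpha_w/\alpha_w$. Any finite quotient of $\Lambda[[\mathbf Z_p^g]]$ factors through level $n$ for large $n$. If $\chi_w=\rho^{\pm1}$ in this quotient, then $\xi_w\chi_w=\boldsymbol\alpha_w^{\pm1}$, and $\boldsymbol\Theta$ maps to zero by Lemma 2.1.1(1). Hence, for each sign, $\boldsymbol\Theta$ lies in the ideal generated by the elements $\chi_w(y)-\rho(y)^{\pm1}$. As formal series,
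$$\boldsymbol\Theta(X,\ \ell'\pm\log\rho)=0\qquad(\ell'\in V').$$

Setting $X=0$ gives $\Theta|_{V'}=0$. Subtracting the two identities and taking the coefficient of $X$ gives $\partial_k\Theta|_{V'}=0$ for $k=k_v\circ N_{M_w/F_v}$. By Step 1 we are done if $M_w=F_v$. Otherwise it remains to treat those $k$ which are anti-invariant under $\mathrm{Gal}(M_w/F_v)$.

*Step 4: anti-invariant directions.* Now $\xi=1$ and $\Pi_w$ is the Steinberg representation. Write $\mathcal C=\mathcal C^w\otimes\mathcal C(1)$. By [Ge, §2.2], we may take $\kappa$ to come from $\mathcal H^b(\mathcal C^w\otimes\mathrm{St})$. Moreover, after inverting $p$, the obstruction to lifting it to $\mathcal H^b(\mathcal C^w\otimes\mathcal E(k))$ is a fixed class times the automorphic $\mathcal L$-invariant $\mathcal L_k$.

This invariant is linear in $k$, and is unchanged when $k$ is conjugated [Ge, §3.1]. It therefore vanishes for anti-invariant $k$, and a multiple of $\kappa$ lifts. Arguing as in Step 3 with Lemma 2.1.1(2), we find $\Theta(\ell'+\varepsilon k)=0$ modulo $\varepsilon^2$ for $\ell'\in V'$. ∎

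### 3.4. Leading terms

**Theorem 3.4.1.** *The series $\Theta$ has order at least $|S|$, and its part of degree $|S|$ is $L(A,\xi,1)\prod_{w\in S}\lambda_w$. If $L(A,\xi,1)=0$, its part of degree $|S|+1$ is*
$$\Phi=\mathfrak a\prod_{w\in S}\lambda_w-\sum_{w\in S}\mathfrak b_w\prod_{w'\ne w}\lambda_{w'}\tag{3.4.1}$$
*for a unique linear form $\mathfrak a$ on limit logarithms and unique quadratic forms $\mathfrak b_w$ on $\mathrm{Hom}(\mathcal O_w^\times,L)$. In that case $\Theta^{\{w\}}=\mathfrak a\lambda_w-\mathfrak b_w$ up to terms of degree at least three.*

*Proof.* For a large tuple, choose coordinates on $V$ which include, for each $w\in S$, the form $\lambda_w$ and coordinates $y_w$ for $\ell_w|_{\mathcal O_w^\times}$. By Proposition 3.3.1, for each $w$, every monomial of $\Theta$ is divisible by $\lambda_w$ or has degree at least two in the $y_w$.

This gives the order of vanishing and the shape of the two lowest parts. It also gives uniqueness, and hence independence of the tuple.

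On tuples unramified at $S\smallsetminus J$ we have $\Theta=\Theta^J\prod_{w\notin J}(1-e^{-\lambda_w})$, and by Lemma 3.2.1 we can arrange that these factors are non-zero. The case $J=\emptyset$ identifies the constant as $\Theta^\emptyset(0)=L(A,\xi,1)$. The case $J=\{w\}$ gives the last assertion. ∎

This proves (1.1.1) when $r=0$. Suppose now that $\xi=1$, that $r=1$, and that $P$ spans $A(M)\otimes\mathbf Q$. Define the error terms
$$\mathfrak a^\circ(\ell)=\mathfrak a(\ell)-C\,h_\ell(P,P),\qquad\mathfrak b_w^\circ(\ell)=\mathfrak b_w(\ell)-C\,\frac{\ell_w(u_w)^2}{\mathrm{ord}_w(q_w)}.$$
The first is defined on logarithms, and the second on all local homomorphisms. Let $\Phi^\circ$ be (3.4.1) formed from the error terms. Then (1.1.1) says that $\Phi^\circ$ vanishes on logarithms.

If $M$ is CM, then $\theta_Q$ is invariant under conjugation up to $\doteq$, for $Q$ stable under conjugation. Also $\bar P=\pm P$. Writing $\ell=s+t$ as in §1.2, and $\mathfrak b_w(\cdot,\cdot)$ for the bilinear form, we obtain the following identities. They hold equally for the error terms.

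- We have $\mathfrak a(t)=0$.
- If $w=\bar w$, then
$$\lambda_w(\ell)=\lambda_w(s),\qquad\mathfrak b_w(\ell)=\mathfrak b_w(s)+\mathfrak b_w(t).\tag{3.4.2}$$
- If $w\neq\bar w$, then $\mathfrak b_{\bar w}(s+t)=\mathfrak b_w(s-t)$, and likewise for $\lambda$. Hence
$$(\mathfrak b_w\lambda_{\bar w}+\mathfrak b_{\bar w}\lambda_w)(\ell)=2\lambda_w(s)\big(\mathfrak b_w(s)+\mathfrak b_w(t)\big)-4\lambda_w(t)\,\mathfrak b_w(s,t).\tag{3.4.3}$$

**Lemma 3.4.2** (Artin formalism). *Let $E$ be modular over a totally real field $F_0$, and let $M$ be a totally real or CM abelian extension of $F_0$. Suppose that $r(E)=r(E_M)=1$ and that $P\in E(F_0)$ spans $E(M)\otimes\mathbf Q$. Put $L^\flat=\prod_{\xi\ne1}L(E,\xi,1)\neq0$, the product being over characters of $\mathrm{Gal}(M/F_0)$. Then, for $v\mid p$,*
$$\mathfrak a_M^\circ(s\circ N)=L^\flat\,\mathfrak a_{F_0}^\circ(s),\qquad\sum_{w\mid v}\mathfrak b_w^\circ(s_v\circ N)=f_vL^\flat\,\mathfrak b_v^\circ(s_v).$$
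*Here $s$ is a logarithm of $F_0$, $s_v$ is any local homomorphism, $f_v$ is the residue degree in $M/F_0$, and $\mathfrak b^\circ=0$ at non-exceptional primes.*

*Proof.* The number of exceptional primes $w\mid v$ equals the number of $\xi$ with $\alpha_v\xi_v=1$. Inductivity of $L$- and $\gamma$-factors gives
$$\theta_M(\chi\circ N)\doteq\prod_{w\in S}f_w\cdot\prod_\xi\theta_\xi(\chi),$$
where $f_w=f_v$ for $w\mid v$. The constant is found at each $v$ by letting $\chi_v$ tend to $1$ through unramified characters.

Pass to the limit on a tuple which is large for all $\xi$. Apply Theorem 3.4.1, and use $\lambda_w(s\circ N)=f_v\lambda_v(s)$. This gives an identity of rational functions
$$\Big(\mathfrak a_M-\sum_w\frac{\mathfrak b_w}{\lambda_w}\Big)\circ N=L^\flat\Big(\mathfrak a_{F_0}-\sum_v\frac{\mathfrak b_v}{\lambda_v}\Big).$$
Comparing poles gives the two relations for $\mathfrak a$ and $\mathfrak b$.

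The subtracted terms satisfy the same relations. Indeed, both heights are multiplied by $[M:F_0]$. If $v$ is exceptional, then $N(u_w)=u_v^{[M_w:F_{0,v}]}$. If $w$ is exceptional and $v$ is not, then the local Galois group acts on $u_w$ by $\alpha_v\neq1$, so $N(u_w)=1$. ∎

## 4. Anticyclotomic theory

We keep the setting of §2.3. We choose a pure tensor $f\in\pi$, spherical outside $\Sigma$, such that $P:=P(f,\mathbf 1)\neq0$. We may replace $f$ by a fixed multiple at any point, and in particular we take it to be a morphism from the Shimura curve to $E$.

### 4.1. Split primes

**Proposition 4.1.1.** *Suppose that all primes above $p$ split in $K/F$, and let $s$ be an invariant logarithm. Then $\mathfrak a^\circ(s)=0$, and for each $w\in S$,*
$$\mathfrak b_w^\circ(s,\cdot)=0,\qquad\lambda_w(s)\,\mathfrak b_w^\circ=0.$$

*Proof.* If $S=\emptyset$, compare parts 1 and 2 of Theorem 2.3.1 at $\chi=\mathbf 1$. Otherwise fix $w\in S$, above $v$, and put $S'=S\smallsetminus\{w,\bar w\}$. We may take the components of $f$ below $S$ to be the vectors $\varphi$ of §2.1.

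*Step 1: Heegner points.* By Lemma 3.2.1, choose limit logarithms $t^i=\ell^i-\bar\ell^i$, for $1\le i\le g$, whose auxiliary primes lie over distinct rational primes. We require that they vanish above $\Sigma$ outside $S$. We also require that their components at $S$ span exactly the anti-invariant systems which are unramified at $S'$.

They cut out a ring class extension $H_n/K$ with group $G_n=(\mathbf Z/p^n)^g$. This group is generated by inertia at the auxiliary primes, so $A(H_n)[p^\infty]=A(K)[p^\infty]$. Let $\delta_n=\prod(a_{\mathfrak q}-2)$, over the $g$ auxiliary primes of $F$.

Fix a compact open subgroup $W\subset T(\mathbf A^\infty)$ which fixes $f$, is maximal below $S$ and outside $\Sigma$, and meets $T(F)$ trivially. Let $N_W$ be its class number. For $j$ large, let $W_n\subset W$ consist of the elements congruent to $1$ modulo $v^j$ and modulo the auxiliary primes.

Let $\eta_n\in\mathbf B^\times$ have components $\left(\begin{smallmatrix}\varpi^j&1\\0&1\end{smallmatrix}\right)$ at $v$ and $\left(\begin{smallmatrix}1&1/\varpi\\0&1\end{smallmatrix}\right)$ at the auxiliary primes. The point $f(z\eta_n)$ is defined over the class field of $W_n$. Let $x_n$ be its trace to $H_n$, and choose a lift $\tilde x_n\in A^\dagger(H_n)$. For a character $\chi$ of $G_n$,
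$$\sum_{\sigma\in G_n}\chi(\sigma)\,\sigma x_n=N_W\,P(f_\chi,\chi),$$
where $f_\chi$ has components (2.1.1) at $v$ and (2.1.2) at the auxiliary primes.

Suppose that $\chi$ is non-trivial at every prime of $S$. Then the Tate periods do not contribute to the $\chi$-part of $A^\dagger(H_n)$. Theorem 2.3.1 and (2.3.1) give
$$\partial_s\theta_{Q_n}(\chi)\doteq\frac{C}{(N_W\delta_n)^2}\prod_{w'\in S'}e_{w'}(\chi)\cdot\sum_{\sigma\in G_n}\chi(\sigma)\,\tilde h_s^{H_n}(\sigma\tilde x_n,\tilde x_n).\tag{4.1.1}$$

*Step 2: dividing the points.* From now on we tensor the groups of points with $\mathbf Z_p$. The trace of $x_n$ to $K$ is torsion, because the component of $f_{\mathbf 1}$ at $v$ is $\varphi-d(\varpi)\varphi$. After scaling $f$ and $\tilde x_n$, the trace of $\tilde x_n$ is therefore of the form $\sum_{w'\in S}m_{n,w'}q_{w'}$.

Each $q_{w'}^{m_{n,w'}}$ is a local norm from $H_n$, and $t^i_{w'}(q_{w'})\ne0$ for some $i$. So after a further fixed scaling the trace is $p^nr_n$, with $r_n$ in the span of the $q_{w'}$.

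Let $t=\sum a_it^i$ with $(a_i)\in\mathbf Z^g$ primitive. It cuts out a cyclic subextension $H_t\subset H_n$ of degree $p^n$, with a generator $\gamma$ such that $t_n(\gamma)=1$. The element
$$y_n=\mathrm{Tr}_{H_n/H_t}\,\tilde x_n-r_n$$
has trace zero to $K$.

We claim that $H^1(\langle\gamma\rangle,A^\dagger(H_t))$ has exponent bounded independently of $n$ and $t$. It injects into $H^1(K,A)$, since the periods span a permutation module. Its elements are locally trivial in the following places:

- at $S$, by Hilbert's Theorem 90;
- at the other primes above $\Sigma$, which split completely;
- at the good primes which are unramified in $H_t$.

At an auxiliary prime, $H^1(K_{\mathfrak q},A)[p^\infty]$ is killed by $N\mathfrak q+1-a_{\mathfrak q}$. This is congruent to $2-a_{\mathfrak q}$ modulo $p^n$, so it has bounded valuation. The claim follows because $\text{Ш}(A)[p^\infty]$ is finite.

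After a last fixed scaling, we can therefore write $y_n=(\gamma-1)y_n'$ in $A^\dagger(H_t)$. Put
$$P'(t)=\lim_n\frac{\mathrm{Tr}_{H_t/K}\,y_n'}{N_W\delta_n}\ \in A^\dagger(K)\otimes\mathbf Q_p.$$

*Step 3: computing $P'(t)$.* Let $D=\sum_{i=0}^{p^n-1}i\gamma^i$. From $D(\gamma-1)=p^n-\mathrm{Tr}$ we get
$$2\,\mathrm{Tr}\,y_n'\equiv-2\sum_{\sigma\in G_n}t_n(\sigma)\,\sigma\tilde x_n\pmod{p^nA^\dagger(H_n)}.\tag{4.1.2}$$
The kernel of $A^\dagger(K)/p^n\to A^\dagger(H_n)/p^n$ is killed by $|A(K)[p^\infty]|$. Hence $P'(t)$ is linear in $t$.

Write $P'(t)=a(t)P+\sum_{w'\in S}m_{w'}(t)q_{w'}$, where $P$ carries its unit lifts. The components of $\mathrm{Tr}\,y_n'$ are local norms from $H_t$. So for each $w'\in S$,
$$a(t)\,t_{w'}(u_{w'})+m_{w'}(t)\,t_{w'}(q_{w'})=0.$$
This holds for all primitive $t$, and hence as an identity of polynomials. It gives $m_{w'}=0$ for $w'\in S'$. Since $P$ is not torsion, the linear forms $t_w(u_w)$ and $t_w(q_w)$ are independent. Thus $a$ is a constant multiple of $\lambda_w$.

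To find the constant, take $t_w$ unramified and non-zero. Summing the test vector over $\mathcal O_v^\times$ gives, up to torsion,
$$\mathrm{Tr}_{H_n/H_t}\,x_n=(1-\gamma^{\pm t_w(\varpi)})\,x_n^0.$$
Here $x_n^0$ is constructed using $\varphi$ at $v$, and has trace $N_W\delta_nP$. The sign depends only on the normalisation of reciprocity. Applying $D$ and using (4.1.2) gives $a=\pm\lambda_w$.

Put $\lambda=\lambda_w$ and $o=\mathrm{ord}_w(q_w)$. Identify $K_w$ and $K_{\bar w}$ with $F_v$, so that $t_{\bar w}=-t_w$ and $u_{\bar w}=u_w^{\pm1}$. We have shown that
$$\pm P'(t)=\lambda(t)P-\frac{t_w(u_w)}{o}\,q_w-\frac{t_w(u_{\bar w})}{o}\,q_{\bar w}.$$
Therefore
$$\tilde h_s(P'(t),P'(t))=\lambda(t)^2h_s(P,P)-4\lambda(t)\frac{s_w(u_w)t_w(u_w)}o+2\lambda(s)\frac{t_w(u_w)^2}o.\tag{4.1.3}$$

*Step 4: comparison.* Suppose that $\lambda_{w'}(t)\ne0$ for all $w'\in S$. For a non-trivial character $\chi$ of $\langle\gamma\rangle$, the sum in (4.1.1) is the value at $\chi$ of
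$$(2-[\gamma]-[\gamma^{-1}])\sum_{\sigma\in\langle\gamma\rangle}\tilde h_s^{H_t}(\sigma y_n',y_n')\,[\sigma].$$
The last sum has bounded denominators by §2.2, and its augmentation is $\tilde h_s(\mathrm{Tr}\,y_n',\mathrm{Tr}\,y_n')$.

After multiplication by $\prod_{w'\in S}(\chi_{w'}(q_{w'})-1)$, the relation (4.1.1) holds for all characters of $\langle\gamma\rangle$. This factor has non-zero limit, so we may pass to the limit and cancel it. The terms of degree $|S|$ give
$$\partial_s\Phi(t)=-C\,\tilde h_s(P'(t),P'(t))\prod_{w'\in S'}\lambda_{w'}(t).$$
On the other hand, $t$ is unramified at $S'$, so (3.4.1) and (3.4.3) give
$$\partial_s\Phi(t)=-\big(\mathfrak a(s)\lambda(t)^2-4\lambda(t)\mathfrak b_w(s,t)+2\lambda(s)\mathfrak b_w(t)\big)\prod_{w'\in S'}\lambda_{w'}(t).$$
Comparing with (4.1.3), we find
$$\mathfrak a^\circ(s)\lambda(t)^2-4\lambda(t)\,\mathfrak b_w^\circ(s,t)+2\lambda(s)\,\mathfrak b_w^\circ(t)=0$$
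for a Zariski dense set of $t_w$. Since $\lambda(t)$ is a coordinate independent of $t_w|_{\mathcal O_w^\times}$, the three terms vanish separately. ∎

### 4.2. Non-split primes

In this subsection nothing is assumed on the splitting of the other primes above $p$.

**Proposition 4.2.1.** *Let $w\in S$ be inert or ramified over $v$. Then $\mathfrak b_w^\circ(t_w)=0$ for every continuous homomorphism $t_w\colon K_w^\times/F_v^\times\to\mathbf Z_p$.*

*Proof.* Replacing $E$ by its twist by $K/F$ if necessary, we may assume that it has split multiplicative reduction at $v$. Then $\mathbf B_v$ is ramified and $\pi_v$ is trivial.

Let $B$ be the totally definite algebra which agrees with $\mathbf B$ away from $v$ and is split at $v$. Identify $B_v=\mathrm{End}_{F_v}(K_w)$, so that $\mathbf P^1(F_v)=T(F_v)$. Write $\mathcal O_w=\mathcal O_v+\mathcal O_v\omega$, and use the coordinate $x\mapsto x+\omega$ on this line. Put $\nu=Nv$.

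*Step 1: uniformisation.* The map $f$ factors through the quotient $\mathrm{Sh}$ of the Shimura tower by $\mathbf B_v^\times$, the centre and a neat level $U^v$. The Čerednik–Drinfeld theorem gives, over $F_v$,
$$\mathrm{Sh}^{\rm an}=B^\times\backslash(\Omega\times Y),\qquad Y=B^\times(\mathbf A^{v\infty})/\mathbf A^{v\infty,\times}U^v,$$
where $\Omega$ is Drinfeld's upper half-plane.

By the Manin–Drinfeld uniformisation of the Jacobian (see [BD], [BG, §4]), $f$ corresponds to a $B^\times$-equivariant family $(\mu_y)_{y\in Y}$ of $\mathbf Z$-valued measures of mass zero on $\mathbf P^1(F_v)$. It satisfies
$$f(z_1,y)-f(z_2,y)=\int^{\times}\frac{x-z_1}{x-z_2}\,d\mu_y(x)\ \bmod q_v^{\mathbf Z},\qquad\sum_e\mu(e)^2=\mathrm{ord}_v(q_v)\deg f.\tag{4.2.1}$$
The integral is multiplicative. The sum is over the unoriented edges of the dual graph, and is the monodromy pairing.

For a locally constant function $\phi$ on $\mathbf P^1(F_v)$, the function
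$$f\otimes\phi\colon(b_v,y)\mapsto\int b_v\phi\,d\mu_y$$
is an automorphic form on $B^\times$. This identifies the Jacquet–Langlands transfer with the tensor product of $\pi^v$ and the Steinberg representation.

The dual graph is $(\nu+1)$-regular. If it has $n_e$ edges, then $\mathrm{vol}(\mathrm{Sh})=2n_e(\nu-1)/(\nu+1)$. Hence
$$(f\otimes1_{\mathcal O_v},\,f\otimes1_{\mathcal O_v})=\frac2{n_e}\sum_e\mu(e)^2=4\,\mathrm{ord}_v(q_v)\,\frac{\nu-1}{\nu+1}\,(f,f).\tag{4.2.2}$$

*Step 2: a local integral.* The invariant pairing on the Steinberg representation is
$$\langle\phi_1,\phi_2\rangle=\frac12\iint(\phi_1(x)-\phi_1(y))(\phi_2(x)-\phi_2(y))\,\frac{dx\,dy}{|x-y|^2},$$
and $\langle1_{\mathcal O_v},1_{\mathcal O_v}\rangle=1/\nu$. The Haar measure $dx/|N(x+\omega)|$ on $T(F_v)$ has total mass $\mathsf m=1+1/\nu$ in the inert case, and $\mathsf m=2$ in the ramified case.

View a character $\chi$ of $T(F_v)$ as a function on $\mathbf P^1(F_v)$. By $T(F_v)$-invariance we may compute the inner integral at $y=\infty$, and we get
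$$\langle\chi,\chi^{-1}\rangle=\mathsf m\,I(\chi),\qquad I(\chi)=\int_{F_v}(1-\chi(x+\omega))\,dx.$$

Compute $\tau(\chi)$ with the character $a+b\omega\mapsto\psi(b)$ of $K_w$, which has level zero. Over a large ball,
$$\tau(\chi)=\iint(\chi(a+b\omega)-1)\,\psi(b)\,da\,db.$$
The integral in $a$ depends only on $|b|$, so only $|b|\le\nu$ contributes. There it equals $-|b|\,I(\chi)$. Since $\int_{|b|\le\nu}|b|\psi(b)\,db=-\nu^2/(\nu+1)$, we obtain
$$\tau(\chi)=\frac{\nu^2}{\nu+1}\,I(\chi).$$

Together with (4.2.2), this gives, in both the inert and the ramified case,
$$(f\otimes\chi,\,f\otimes\chi^{-1})\doteq4\,\mathrm{ord}_w(q_w)\,(1-Nw^{-1})\,\tau(\chi)\,(f,f).\tag{4.2.3}$$
Note that $1-Nw^{-1}=L_w(A,1)^{-1}$.

*Step 3: the derivative.* After scaling $t_w$, Lemma 3.2.1 gives a limit logarithm $t=\ell-\bar\ell$ with component $t_w$ at $w$ and $0$ at the other primes above $\Sigma$. Let $\mathfrak q_n$ be its auxiliary prime in $F$, and put $\delta_n=a_{\mathfrak q_n}-2$.

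For $\chi$ factoring through $t_n$, let $f_\chi$ be $f\otimes\chi_w$ with the component (2.1.2) at $\mathfrak q_n$. Parts 1 and 3 of Theorem 2.3.1, with (4.2.3), give
$$\theta_{Q_n}^{\{w\}}(\chi)\doteq\frac C{\mathrm{ord}_w(q_w)}\cdot\frac{p(f_\chi,\chi)}{\delta_n}\cdot\frac{p(f_{\chi^{-1}},\chi^{-1})}{\delta_n}.\tag{4.2.4}$$
Both sides vanish if $\chi_w=1$.

Define $W$, $N_W$, $W_n$ and $\eta_n$ as in §4.1, but omitting the place $v$, and without requiring $W$ to be maximal below $S$. Then
$$p(f_\chi,\chi)=N_W^{-1}\sum_a\chi(a)\int\chi_w\,d\mu_{a\eta_n},$$
where $a$ runs over representatives of $T(F)\backslash T(\mathbf A^{v\infty})/W_n$. The sum is the value at $\chi$ of an element of $\mathbf Z[\mathbf Z/p^n]$. This element has augmentation zero, and its first derivative is $\sum_a\int t_w\,d\mu_{a\eta_n}$ modulo $p^n$.

The fixed points of $T(F_v)$ on $\Omega$ are $-\omega$ and $-\bar\omega$. They uniformise the CM point and its conjugate over $F_v$. Moreover
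$$t_w(x+\omega)=\tfrac12\,t_w\Big(\frac{x+\omega}{x+\bar\omega}\Big),\qquad t_w(q_w)=0,\qquad\sum_af(za\eta_n)=N_W\delta_nP.$$
So (4.2.1) gives
$$\sum_a\int t_w\,d\mu_{a\eta_n}=\pm\tfrac12N_W\delta_n\,t_w(u_w/\bar u_w)=\pm N_W\delta_n\,t_w(u_w).$$

Passing to the limit in (4.2.4), we obtain
$$\Theta^{\{w\}}(xt)=-C\,\frac{t_w(u_w)^2}{\mathrm{ord}_w(q_w)}\,x^2+O(x^3).$$
By Theorem 3.4.1 the coefficient of $x^2$ is $-\mathfrak b_w(t_w)$, since $\lambda_w(t)=0$. ∎

## 5. Proofs of the main theorems

### 5.1. Proof of Theorem C

The order of vanishing is given by Theorem 3.4.1. Suppose that no prime of $S$ is split. Then (3.4.1), (3.4.2) and $\mathfrak a(t)=0$ give
$$\Phi(s+t)=\Phi(s)-\sum_{w\in S}\mathfrak b_w(t)\prod_{w'\neq w}\lambda_{w'}(s),$$
and Proposition 4.2.1 computes $\mathfrak b_w(t)$. The same argument for the error terms gives
$$\Phi^\circ(s+t)=\Phi^\circ(s).\tag{5.1.1}$$
∎

### 5.2. Proof of Theorem B

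**Case $r=0$.** The identity (1.1.1) is Theorem 3.4.1. The groups $A(K)$ and $\text{Ш}(A)[p^\infty]$ are finite by Nekovář's theorem for non-CM modular elliptic curves with non-zero central value [N12], applied to $E$ and, if $K\neq F$, to its twist by $K/F$.

**Case $r=1$, $K=F$.** We first choose a CM extension $K'/F$ in which all primes above $p$ split and $r(E_{K'})=1$.

If $[F:\mathbf Q]$ is odd, we require all bad primes to split. If it is even, we make one exception, at the prime $v_0$ given by (H). There we prescribe a quadratic field whose torus fixes a non-zero vector in the Jacquet–Langlands transfer to the division algebra; such a field exists by [Wa]. In both cases the root number of $E_{K'}$ is $-1$. By [FH], these local conditions can be met with the twist of $E$ by $K'/F$ having non-zero central value.

The assertions on the rank and on Ш follow from §2.3. Proposition 4.1.1 for $K'$, with Lemma 3.4.2, shows that for every logarithm $s$ of $F$ and every exceptional $v$,
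$$\mathfrak a_F^\circ(s)=0,\qquad\mathfrak b_v^\circ(s,\cdot)=0,\qquad\lambda_v(s)\,\mathfrak b_v^\circ=0.\tag{5.2.1}$$
In particular $\Phi^\circ(s)=0$. This case does not use the absence of complex multiplication.

**Case $r=1$, $K$ a CM field.** The assertions on the rank and on Ш follow from §2.3. Twisting $E$ by $K/F$ changes neither $A$ nor (H), so we may assume that $r(E)=1$. Then (5.2.1) holds.

Write a logarithm of $K$ as $s+t$, and note that $s$ factors through the norm. Lemma 3.4.2 gives $\mathfrak a^\circ(s+t)=\mathfrak a^\circ(s)=0$.

Let $w\in S$ be non-split. Then $\mathfrak b_w^\circ(s)=0$ by Lemma 3.4.2 and (5.2.1), and $\mathfrak b_w^\circ(t)=0$ by Proposition 4.2.1. So $\mathfrak b_w^\circ(s+t)=0$ by (3.4.2).

Let $w\in S$ be split. Then $\mathfrak b_w^\circ=\frac12L^\flat\,\mathfrak b_v^\circ$ by Lemma 3.4.2. By (3.4.3), the contribution of $w$ and $\bar w$ to $\Phi^\circ(s+t)$ is a multiple of
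$$2\lambda_w(s)\big(\mathfrak b_w^\circ(s)+\mathfrak b_w^\circ(t)\big)-4\lambda_w(t)\,\mathfrak b_w^\circ(s,t),$$
which vanishes by (5.2.1). Hence $\Phi^\circ(s+t)=0$.

**Condition (H).** The algebra $\mathbf B$ is ramified at an odd number of places, including all the infinite ones. By the Tunnell–Saito criterion, it is ramified at $v\mid p$ exactly when $v$ lies below a non-split exceptional prime. Suppose that the number of these primes and $[F:\mathbf Q]$ are both even. Then $\mathbf B$ is ramified at some finite $v\nmid p$, and the representation of $E$ is in the discrete series there. ∎

### 5.3. Proof of Theorem A

The field $K$ is totally real or CM. By solvable base change, $E$ is modular over its maximal real subfield $F$. We have $L(A,s)=\prod_\xi L(E,\xi,s)$, the product being over the characters of $\mathrm{Gal}(K/\mathbf Q)$.

**Case $r=0$.** The finiteness statements are Kato's theorem [Ka, Corollary 14.3]. The identity (1.1.1) is the interpolation property if $S=\emptyset$, and Theorem 3.4.1 otherwise.

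**Case $r=1$.** Exactly one factor vanishes at $1$. Its character equals its own conjugate, so after a quadratic twist which does not change $A$ we may assume that it is $L(E,s)$. The assertions on the rank and on Ш follow from the theorems of Gross–Zagier, Kolyvagin and Kato.

Condition (H) holds over $\mathbf Q$, so (5.2.1) holds for $E/\mathbf Q$. Let $s$ be the cyclotomic logarithm of $K$. Lemma 3.4.2 for $K/\mathbf Q$ gives
$$\mathfrak a^\circ(s)=0,\qquad\sum_{w\in S}\mathfrak b_w^\circ(s)=0.$$
The numbers $\lambda_w(s)$ are all equal, so $\Phi^\circ(s)=0$.

By Brumer's theorem [Br], every logarithm of $F$ is a multiple of the cyclotomic one. This finishes the proof if $K=F$. By (5.1.1), it also finishes the proof if $K$ is CM and no exceptional prime is split over $F$.

In the remaining case $S\neq\emptyset$, so $E$ has no complex multiplication. Since $K/\mathbf Q$ is abelian, all primes above $p$ split in $K/F$. Theorem B then applies. ∎
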